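# Sharp critical slowing down for the Hopfield model at small load

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat-bath Glauber dynamics of the Hopfield model with $N$ spins and $M\sim\alpha N$ Gaussian patterns, for loads $\alpha$ below an absolute constant. We show that the relaxation time has exact order $\min\{(\beta_c-\beta)^{-2},N^{2/3}\}$ throughout the paramagnetic phase and the critical window, where $\beta_c=(1+\sqrt{M/N})^{-1}$. For each fixed temperature in the paramagnetic phase, the mixing time is $O(\log N)$. The proof is a renormalization along the upper edge of the spectrum of the couplings. At each scale, a fast radial variable is averaged out by an explicit corrector.

*Keywords:* Hopfield model · spin glasses · Glauber dynamics · spectral gap · critical exponents · time-scale separation

## 1 Introduction

Near a continuous phase transition, local dynamics become slow. For the Curie–Weiss ferromagnet this effect is understood precisely. When each spin is updated at rate one, the relaxation time has order $\min\{(1-\beta)^{-1},N^{1/2}\}$ for $\beta\le1$ [LLP, DLP]. The analysis rests on the presence of a single slow variable, the magnetization. At a spin glass transition there are slow variables on every scale.

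We consider the Hopfield model [Ho] with a number of patterns proportional to the volume. Amit, Gutfreund and Sompolinsky [AGS] predicted that its paramagnetic phase ends in a continuous spin glass transition at $\beta=(1+\sqrt\alpha)^{-1}$. For the static theory, see [Ta] for the paramagnetic phase and [CCM, ABC] for the free energy.

For the dynamics, mean-field theory predicts that the relaxation time at such a transition diverges with exponent $2$ [KS, SZ, Sz]. Simulations support the order $N^{2/3}$ at the critical point [BC]. These predictions were formulated for the Sherrington–Kirkpatrick (SK) model, where recent work establishes a spectral gap at each fixed $\beta<1$ [O1] and relaxation and mixing times $N^{2/3+o(1)}$ at $\beta=1$ [O2]. In that work the exact order $N^{2/3}$ is obtained for linear observables, but not for the spectral gap.

Less is known for the Hopfield model. The spectral condition of [BB, EKZ] applies when $\beta<(1+\sqrt\alpha)^{-2}$; see [AKV] for a refinement and [HS] for results with external fields. To our knowledge, no bound reaches the transition line at any positive load.

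In this paper we determine the order of the relaxation time for Gaussian patterns and small positive load. The results have the following features.

- The dynamics mixes in time $O(\log N)$ in the whole paramagnetic phase.
- At criticality the relaxation time has order $N^{2/3}$, with no $N^{o(1)}$ or logarithmic loss. We are not aware of another Ising spin glass with couplings of extensive rank for which this is known.
- The bounds are uniform in the temperature. They give the exponent $2$ and locate the crossover at distance $N^{-1/3}$ from the critical point.

We decompose the Gibbs measure by Gaussian convolutions, as in [BB, BD, CE]. Truncating the spectrum of the couplings, and using the rotational randomness left in the truncated eigenspace, is the "spectral cap" method of [O2]. We use no theorem from that paper. The comparison between the cube and the sphere is due to Comets [Co] and, at criticality, to Du and Huang [DH]; see also [DGHL]. The elimination of fast variables by correctors goes back to [PSV]. It is developed for non-linear generators in [FK], and for critical disordered spin dynamics in [CK]. We use it in the integrated form familiar from Lyapunov criteria [BBCG].

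Two estimates are responsible for the sharpness. The first is a weighted Poincaré inequality in which atypical values of the radius cause no loss. The second is a two-sided expansion of the covariance, whose errors are summable over the scales down to a bounded number of modes.

Section 2 states the results and Section 3 sets up the renormalization. Sections 4 and 5 contain the two estimates, and Section 6 proves the theorems. The appendices contain the random matrix estimates and the comparison with the sphere.

## 2 Model and main results

### 2.1 Notation and definitions

We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms, and $\pi[\varphi]$ for $\int\varphi\,d\pi$. For $K'\le K$, we identify $\mathbb R^{K'}$ with the span of the first $K'$ coordinates of $\mathbb R^K$.

The letters $c,C$ and the symbols $\lesssim,\asymp$ refer to absolute constants. In particular, these do not depend on $\alpha$. Any other dependence is shown by a subscript.

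We freely use the Hanson–Wright inequality and concentration on the sphere [Ve], as well as the Gaussian transport inequality and the Bakry–Émery and Holley–Stroock criteria [BGL].

### 2.2 Description of the model

Let $\Xi$ be an $M\times N$ matrix of independent standard Gaussians, whose rows are the patterns. The Gibbs measure is
$$\nu(\sigma)\propto\exp\Big(\frac{\beta}{2N}|\Xi\sigma|^2\Big),\qquad\sigma\in\{-1,1\}^N .$$
Each spin is resampled at rate one from its conditional law given the others. The Dirichlet form and the relaxation time are
$$\mathcal E(\varphi)=\sum_{i=1}^N\nu\big[\operatorname{Var}(\varphi\mid\sigma_j,\ j\ne i)\big],\qquad t_{\rm rel}=\sup_\varphi\frac{\operatorname{Var}_\nu\varphi}{\mathcal E(\varphi)} .$$
We write $t_{\rm mix}$ for the worst-case total variation mixing time, and set
$$a=\sqrt{M/N},\qquad\beta_c=\frac1{1+a}.$$

### 2.3 Main results

There is an absolute constant $\alpha_0>0$ such that the following two statements hold whenever $M/N\to\alpha\in(0,\alpha_0)$.

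**Theorem 2.1 (Relaxation time up to and at criticality).** For every $\eta>0$ and $Q_0\ge0$ there is $D=D(\alpha,\eta,Q_0)$ such that, for all large $N$ and every $\beta\in(0,\beta_c+Q_0N^{-1/3}]$,
$$\mathbb P\Big[D^{-1}\le t_{\rm rel}\cdot\max\{(\beta_c-\beta)^2,N^{-2/3}\}\le D\Big]\ge1-\eta .$$

In particular, at $\beta=\beta_c$ the variables $N^{-2/3}t_{\rm rel}$ are tight in $(0,\infty)$.

**Theorem 2.2 (Rapid mixing: paramagnetic phase).** For every fixed $\beta<(1+\sqrt\alpha)^{-1}$ there is $D=D(\alpha,\beta)$ such that, with probability tending to one, $t_{\rm rel}\le D$ and $t_{\rm mix}\le D\log N$.

The proof relies on rotation invariance and on a perturbative first step. It therefore does not cover binary patterns or large loads. We also do not determine the order of $t_{\rm mix}$ at criticality.

## 3 Truncated interactions and the spherical approximation

### 3.1 Truncation of the spectrum

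Write $\beta\,\Xi^{\mathsf T}\Xi/N=O^{\mathsf T}\operatorname{diag}(\lambda_1,\dots,\lambda_N)O$, where $\lambda_1\ge\dots\ge\lambda_M>0$ and $\lambda_i=0$ for $i>M$. We may take $O$ Haar distributed and independent of the eigenvalues. Put $y=O\sigma$.

For $0\le\theta\le\lambda_1$, let $K_\theta=\#\{i:\lambda_i>\theta\}$. For $h\in\mathbb R^{K_\theta}$, define
$$F_\theta(h)=\log\ 2^{-N}\sum_\sigma\exp\Big(\frac12\sum_i(\lambda_i\wedge\theta)y_i^2+h\cdot y\Big).$$
Let $\nu_{\theta,h}$ be the corresponding Gibbs measure, with variance $\operatorname{Var}_{\theta,h}$ and Dirichlet form $\mathcal E_{\theta,h}$. Thus $\nu_{0,h}$ is a product measure and $\nu_{\lambda_1,0}=\nu$. The function $F_\theta$ is even, and $\nabla^2F_\theta$ is the covariance of $(y_i)_{i\le K_\theta}$.

A *step* is a pair $\theta<\theta'$. We then write
$$K=K_\theta,\qquad K'=K_{\theta'},\qquad\Delta=\theta'-\theta,\qquad\Gamma=\operatorname{diag}(\lambda_i\wedge\theta'-\theta)_{i\le K}.$$
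Note that $0\prec\Gamma\preceq\Delta I$, with $\Gamma=\Delta I$ on $\mathbb R^{K'}$. The Gaussian Laplace transform gives
$$e^{F_{\theta'}(h')}=\mathbb E\,e^{F_\theta(h'+Z)},\qquad Z\sim\mathcal N(0,\Gamma).\tag{3.1}$$
Likewise, $\nu_{\theta',h'}$ is a mixture of the measures $\nu_{\theta,h}$. The mixing law is $\mathcal N(h',\Gamma)$ reweighted by $e^{F_\theta}$.

### 3.2 The spherical approximation

Let $S^{(j)}_\theta(p)=\sum_{i\le N}(p+(\theta-\lambda_i)_+)^{-j}$ and $S_\theta=S^{(1)}_\theta$. We shall compare $F_\theta$ with
$$F^{\rm sp}_\theta(h)=\frac12\inf_{p>0}\Big\{\frac{|h|^2}p+N(\theta+p-1)-\sum_{i\le N}\log\big(p+(\theta-\lambda_i)_+\big)\Big\}.\tag{3.2}$$
The minimizer $p_\theta(h)$ is the solution of
$$|h|^2/p^2+S_\theta(p)=N.\tag{3.3}$$
It increases with $|h|$, and $p_\theta(0)$ is non-increasing in $\theta$.

**Lemma 3.1.** The $j$-th derivative of $p=p_\theta(h)$ with respect to $|h|^2$ is $O(K_\theta^{-j}p^{1-j})$ for $j=1,2,3$. Moreover, $p^{-1}I-\nabla^2F^{\rm sp}_\theta$ is positive semidefinite, has rank at most one, and has norm at most $1/p$.

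*Proof.* The inverse function $t(p)=p^2(N-S_\theta(p))$ satisfies
$$t'=2t/p+p^2S^{(2)}_\theta\ge K_\theta+2t/p,\qquad|t''|\lesssim t'/p,\qquad|t'''|\lesssim t'/p^2,\tag{3.4}$$
because $S^{(j+1)}_\theta\le S^{(j)}_\theta/p$. This gives the first claim. Since $\nabla F_\theta^{\rm sp}=h/p$, the matrix in the second claim is $2hh^{\mathsf T}/(p^2t')$. ∎

### 3.3 An exact formula for one step

Given a step, choose a unit $s>0$, and put $h=\sqrt s\,x$ and $b=\sqrt s\,h'/\Delta$. The mixing law of $x$ is $\pi_b\propto e^{-V_b}$, where
$$V_b(x)=\tfrac12x\cdot Ax+W(x)-b\cdot x,\qquad A=s(\Gamma^{-1}-\Delta^{-1}I),\qquad W(x)=\frac{s|x|^2}{2\Delta}-F_\theta(\sqrt s\,x).$$
The matrix $A$ is positive semidefinite and vanishes on $\mathbb R^{K'}$. Set
$$f(x)=(F_\theta-F^{\rm sp}_\theta)(\sqrt s\,x),\qquad u=\nabla f,\qquad H=\nabla^2f.$$
Then $W(x)=\Phi(|x|^2)-f(x)$, where $\Phi$ is convex and $\mu:=2\Phi'$ satisfies $\mu(|x|^2)=s/\Delta-s/p_\theta(\sqrt s\,x)$.

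Given $b$, let $p'=p_{\theta'}(h')$ and $p=\Delta+p'$, and define
$$\mu_b=\frac s\Delta-\frac sp,\qquad G=(A+\mu_bI)^{-1},\qquad m=\frac b{\mu_b},\qquad t_b=|m|^2+\operatorname{tr}G,\qquad\gamma_b=\mathcal N(m,G).$$
In the original units,
$$sG_{ii}=\frac{p\,\Gamma_{ii}}{p-\Gamma_{ii}},\qquad p-\Gamma_{ii}=p'+(\theta'-\lambda_i)_+,\qquad\sqrt s\,m=\frac p{p'}h'.\tag{3.5}$$
Equation (3.3) at $\theta'$ therefore reads $st_b/p^2+S_\theta(p)=N$. This means that $\mu(t_b)=\mu_b$.

Let $D_b(x)=\Phi(|x|^2)-\Phi(t_b)-\Phi'(t_b)(|x|^2-t_b)\ge0$. Then $F^{\rm sp}_\theta(\sqrt s\,x)+D_b(x)$ is half the bracket in (3.2), evaluated at our fixed $p$. Inserting this into (3.1) and computing the Gaussian integral, we obtain
$$\hat f(b):=(F_{\theta'}-F^{\rm sp}_{\theta'})(h')=\log\gamma_b\big[e^{f-D_b}\big],\qquad\pi_b\propto e^{f-D_b}\gamma_b.\tag{3.6}$$

We record two further consequences of the mixture representation. If $x'$ denotes the projection of $x$ on $\mathbb R^{K'}$, then
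$$\nabla^2F_{\theta'}(h')=-\Delta^{-1}I+s\Delta^{-2}\operatorname{Cov}_{\pi_b}(x').\tag{3.7}$$
Next, suppose that $\operatorname{Var}_{\pi_b}\psi\le\pi_b[\omega|\nabla\psi|^2]$ for some weight $\omega$ and all $\psi$. Since $\nabla_h\nu_{\theta,h}[\varphi]$ is the covariance of $\varphi$ with $(y_i)_{i\le K}$, the law of total variance gives
$$\operatorname{Var}_{\theta',h'}\varphi\le\pi_b\big[(1+s\omega\|\nabla^2F_\theta(h)\|)\operatorname{Var}_{\theta,h}\varphi\big],\qquad\pi_b[\mathcal E_{\theta,h}(\varphi)]\le\mathcal E_{\theta',h'}(\varphi).\tag{3.8}$$

**Definition 3.2.** Let $B=\{|x|^2\le t_B\}\subset\mathbb R^K$ and $B'\subset\mathbb R^{K'}$ be centered closed balls, where $B'=\{0\}$ is allowed. The step is *$(L,\varepsilon)$-regular* if $\varepsilon\ge K^{-1/4}$ and the following hold.

- **(R1)** We have $t_B\le LK$ and $|\mu|\le L$ on $[0,t_B]$. For $j=1,2,3$, we have $|\mu^{(j)}|\le LK^{-j}$ everywhere.
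- **(R2)** For every $b\in B'$, we have $1/L\le\mu_b\le\mu(t_B)-1/L$, and $\nabla^2W\succeq\mu_bI$ outside $B$.
- **(R3)** We have $\|H\|\le\varepsilon$ on $B$, and $\|H\|\le K$ everywhere.

We always assume that $\varepsilon$ is small in terms of $L$, so that $K$ is large. For $b\in B'$, regularity gives $\|G\|\le L$ and $t_b\le t_B-K/L^2$. Since $f$ is even, it also gives $|u|\le\varepsilon|x|$ on $B$.

### 3.4 The sequence of scales

Until Section 6.3 we assume that $a$ is small, $N$ is large, and $\beta_c-2a\le\beta\le\beta_c+Q_0N^{-1/3}$. For a large parameter $Q\ge Q_0$, put
$$\lambda_+=\beta(1+a)^2,\qquad\kappa_*=a^{-1}\max\{(\beta_c-\beta)^2,Q^2N^{-2/3}\}\le4a.$$
The next lemma is proved in Appendix A.

**Lemma 3.3.** If $Q$ is large in terms of $\alpha$ and $\eta$, then the following hold with probability at least $1-\eta/2$.

(a) We have $|\lambda_1-\lambda_+|\le\kappa_*/2$ and $\lambda_M>\lambda_+-5a$.

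(b) For every $\kappa=5a2^{-j}\ge\kappa_*/2$ with $j\ge0$, we have $K_{\lambda_+-\kappa}\asymp N\sqrt a\,\kappa^{3/2}$ and $p_{\lambda_+-\kappa}(0)\asymp\kappa$.

(c) If $\beta_c-\beta\ge QN^{-1/3}$, then $p_{\lambda_1}(0)\gtrsim\kappa_*$.

We fix such a spectrum, so that probabilities now refer to $O$. Choose an absolute constant $P\ge16$ and an absolute dyadic number $\delta_1\le1/P$ such that, in (b),
$$2P\delta_1\kappa\le p_{\lambda_+-\kappa}(0)\le(P/4-2)\kappa.\tag{3.9}$$
A second dyadic number $\delta_2\le\delta_1$ will be chosen in Section 6.2.

Let $\kappa_0=5a$. Put $\kappa_{k+1}=\delta_1\kappa_k$ for even $k$, and $\kappa_{k+1}=\delta_2\kappa_k$ for odd $k$. Let $n$ be the last index with $\kappa_n\ge\kappa_*$. For $k\le n$, define
$$\theta_k=\lambda_+-\kappa_k,\qquad K_k=K_{\theta_k},\qquad\bar p_k=p_{\theta_k}\wedge P\kappa_k,$$
$$f_k(x)=(F_{\theta_k}-F^{\rm sp}_{\theta_k})(\sqrt{\kappa_k}\,x),\qquad B_k=\{x:p_{\theta_k}(\sqrt{\kappa_k}\,x)\le P\kappa_k\}.$$
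Summing Lemma 3.3(b) over dyadic shells gives
$$S^{(j)}_{\theta_k}(p)\lesssim K_k\kappa_k^{-j}\qquad(p\gtrsim\kappa_k,\ 2\le j\le5).\tag{3.10}$$
Consequently $|x|^2\lesssim K_k$ on $B_k$, and the derivative $t'$ in (3.4) has order $K_k$ there.

**Condition $\mathsf H_k(\varepsilon)$.**

(i) $\|\nabla^2f_k\|\le\varepsilon$ on $B_k$.

(ii) $\|\nabla^2F_{\theta_k}(h)\|\le2/\bar p_k(h)$ for all $h$.

We write $\mathsf H^+_k(\varepsilon)$ if, in addition,

(iii) $\|\nabla^2f_k(x)-\nabla^2f_k(\tilde x)\|_F\le\varepsilon(|x-\tilde x|+K_k^{1/4})$ for $x,\tilde x\in B_k$.

**Lemma 3.4.** Assume $\mathsf H_k(\varepsilon)$ with $\varepsilon\ge K_k^{-1/4}$. Consider a step from $\theta_k$ with $s=\kappa_k$, $B=B_k$ and $\Delta\gtrsim\kappa_k$. Let $\delta\in(0,1]$. If $p'\gtrsim\delta\kappa_k$ and $\Delta+p'\le P\kappa_k/4$ on $B'$, then the step is $(C/\delta,\varepsilon)$-regular.

*Proof.* Properties (R1) and (R3) follow from Lemma 3.1, (3.10) and $\mathsf H_k(\varepsilon)$. For (R2), we have $\mu_b=sp'/(\Delta p)\gtrsim\delta$ and $\mu_b\le s/\Delta-4/P$. On the other hand, $\mu(t_B)=s/\Delta-1/P$, and (ii) gives $\nabla^2W\succeq(s/\Delta-2/P)I$ outside $B$. ∎

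The lemma applies to the step $\theta_k<\theta_{k+1}$, with $\delta=\kappa_{k+1}/\kappa_k$ and $B'=\{b:p'\le P\kappa_{k+1}\}$.

## 4 Averaging of the radius and expansion of the free energy

Throughout this section the step is $(L,\varepsilon)$-regular.

### 4.1 A corrector for the radial variable

The potential $V_b$ need not be convex where $|x|$ is small. However, the Langevin dynamics of $\pi_b$ leaves that region very quickly, so only the curvature at the typical radius should matter. The next statement makes this precise.

**Proposition 4.1.** Let $b\in\mathbb R^{K'}$, and let $b_*$ be the nearest point of $B'$. There is $\bar\varepsilon=C_L\varepsilon$ such that, with $\mathcal B=\{|x|^2\le t_{b_*}-\bar\varepsilon K\}$,
$$\operatorname{Var}_{\pi_b}\psi\le\pi_b[\omega|\nabla\psi|^2],\qquad\omega=\varepsilon\mathbf 1_{\mathcal B}+\frac{1+C_L\varepsilon}{\mu_{b_*}}\mathbf 1_{\mathcal B^c}.$$

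*Proof.* For a vector field $T$, put $\mathcal DT=T\cdot\nabla V_b-\operatorname{div}T$. Integration by parts gives
$$\pi_b[w^2\mathcal DT]=2\pi_b[w\,T\cdot\nabla w].\tag{4.1}$$
We construct $T$ so that $\mathcal DT$ is large on $\mathcal B$.

Let $e=b/|b|$, with $e=0$ if $b=0$, and write $x=x_1e+x_\perp$ with $x_1=x\cdot e$. For $d\in\{0,b_*\}$, let $G_d,m_d$ be the parameters of $\gamma_d$, and set
$$T_d=-G_dx_\perp-2m_d/\mu_d.$$
Abbreviate $\mu=\mu(|x|^2)$, so that $\nabla V_b=(A+\mu I)x-u-b$. On $B$ we get
$$\mathcal DT_d=\operatorname{tr}G_d-|x_\perp|^2+(\mu_d-\mu)\,x_\perp\cdot G_dx_\perp+\frac{2|m_d|}{\mu_d}(|b|-\mu x_1)+O_L(\varepsilon K).$$
Suppose that $\mu\le\mu_d$, and that either $d=0$ or $\mu\ge-\mu_d$. Since $|b|\ge\mu_d|m_d|$, it follows that
$$\mathcal DT_d\ge t_d-|x|^2+(|x_1|-|m_d|)^2-C_L\varepsilon K.\tag{4.2}$$
Also, by (R1) and (R2), $t_0-|x|^2\ge K/L^2$ wherever $\mu\le0$.

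We now patch the two fields. Let $\vartheta$ be the piecewise linear function of $\mu$ that equals $0$ for $\mu\le-\mu_{b_*}$ and $1$ for $\mu\ge0$. Let $\chi$ be the piecewise linear function of $|x|^2$ that equals $1$ on $\mathcal B$ and $0$ for $|x|^2\ge t_{b_*}-\bar\varepsilon K/2$. Put
$$T=\chi\,\big(\vartheta T_{b_*}+(1-\vartheta)T_0\big).$$
Then $|T|\le C_L\sqrt K\chi$. If $\bar\varepsilon/\varepsilon$ is large enough, (4.2) gives $\mathcal DT\ge\chi\bar\varepsilon K/4-C_L/\varepsilon$, where the last term comes from differentiating the cut-offs. By (4.1) and Young's inequality,
$$\pi_b[w^2\mathbf 1_{\mathcal B}]\le\frac{C_L}{\varepsilon^2K}\pi_b[w^2+|\nabla w|^2]\le C_L\varepsilon^2\pi_b[w^2+|\nabla w|^2].\tag{4.3}$$

On $B$ we have $\nabla^2V_b\succeq(\mu-\varepsilon)I$, by convexity of $\Phi$. Together with (R1) and (R2), this gives $\nabla^2V_b\succeq(\mu_{b_*}-C_L\varepsilon-2L\mathbf 1_{\mathcal B})I$ everywhere.

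Let $\mathcal L$ be the Langevin generator of $\pi_b$, and let $\phi\in C_c^\infty$. Apply (4.3), multiplied by $2L+1/\varepsilon$, to each component of $\nabla\phi$. Bochner's identity yields
$$\pi_b[(\mathcal L\phi)^2]=\pi_b\big[\|\nabla^2\phi\|_F^2+\nabla\phi\cdot\nabla^2V_b\nabla\phi\big]\ge\pi_b[|\nabla\phi|^2/\omega].$$
We conclude by the usual duality argument [He]. By Cauchy–Schwarz, $\pi_b[\psi\mathcal L\phi]^2\le\pi_b[\omega|\nabla\psi|^2]\,\pi_b[(\mathcal L\phi)^2]$, and the functions $\mathcal L\phi$ are dense among the centered functions in $L^2(\pi_b)$. ∎

Let $p'_*$ be the value of $p'$ at $b_*$. Applying the proposition to linear functions in (3.7), we obtain
$$\|\nabla^2F_{\theta'}(h')\|\le1/p'_*+C_L\varepsilon s/\Delta^2\qquad\text{for all }h'.\tag{4.4}$$

### 4.2 Expansion of the free energy

Fix $b\in B'$ and a unit vector $w\in\mathbb R^{K'}$. Dots denote derivatives at $r=0$ along $b+rw$. The affine map
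$$x(r)=m(r)+G(r)^{1/2}G^{-1/2}(x-m)$$
transports $\gamma_b$ to $\gamma_{b+rw}$. Its derivatives are
$$\begin{aligned}\dot x&=\frac w{\mu_b}-\frac{\dot\mu_b}2G(x+m),\\ \ddot x&=-\frac{2\dot\mu_b}{\mu_b^2}w+\Big(\frac{2\dot\mu_b^2}{\mu_b^2}-\frac{\ddot\mu_b}{\mu_b}\Big)m+\Big(\frac34\dot\mu_b^2G^2-\frac12\ddot\mu_bG\Big)(x-m).\end{aligned}\tag{4.5}$$

**Proposition 4.2.** For $b,\tilde b\in B'$, the following hold.

(a) For every Borel set $\mathcal A$, we have $\pi_b(\mathcal A)\le e^{C_L\varepsilon^2K}\gamma_b(\mathcal A)^{1/2}$.

(b) We have $\partial_w^2\hat f(b)=\pi_b[\dot x\cdot H\dot x+u\cdot\ddot x]+O_L(\varepsilon^2)$. In particular, $\|\nabla^2\hat f(b)\|\le C_L\varepsilon$.

(c) We have $\|\nabla^2\hat f(b)-\nabla^2\hat f(\tilde b)\|_F\le C_L(\varepsilon|b-\tilde b|+1)$.

*Proof.* (a) Let $\tilde f$ be the product of $f-f(0)$ with a smooth radial cut-off that equals one for $|x|^2\le t_B-K/(4L^2)$ and vanishes outside $B$. We can arrange that
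$$\|\nabla^2\tilde f\|\le C_L\varepsilon,\qquad|\nabla\tilde f|\le C_L\varepsilon\sqrt K,\qquad f-f(0)-D_b\le\tilde f.\tag{4.6}$$
Let us check the last inequality. It is clear where the cut-off equals one. In the remaining shell of $B$, we have $D_b\ge c_LK$, whereas $|f-f(0)|\le C_L\varepsilon K$. Outside $B$, property (R2) shows that $f-D_b$ is concave along rays, with negative radial derivative on $\partial B$.

With $\gamma_b$-probability at least $1/2$, both $||x|^2-t_b|\le C_L\sqrt K$ and $\tilde f\ge\gamma_b[\tilde f]-C_L\varepsilon\sqrt K$ hold. On this event, $D_b\le C_L$ and $\tilde f=f-f(0)$. As $\varepsilon^2K\ge1$, it follows that
$$d\pi_b/d\gamma_b\le\exp\big(\tilde f-\gamma_b[\tilde f]+C_L\varepsilon^2K\big).$$
Cauchy–Schwarz and Gaussian concentration now give (a).

(b) Call a quadratic polynomial *standard* if its Hessian is $O_L(1)$ in operator norm and its gradient at the origin is $O_L(\sqrt K)$. By (a) and the Hanson–Wright inequality, every standard $\rho$ satisfies
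$$\|\rho-\gamma_b[\rho]\|_{L^j(\pi_b)}\le C_{L,j}\,\varepsilon K.\tag{4.7}$$
For the same reason, $\pi_b(B^c)\le e^{-c_LK}$. By (R3), the $L^j(\pi_b)$ norms of $\|H\|$ and $|u|/\sqrt K$ are therefore $O_{L,j}(\varepsilon)$.

The right-hand side of the equation $\mu_b=\mu\big(|b|^2/\mu_b^2+\operatorname{tr}(A+\mu_bI)^{-1}\big)$ is non-increasing in $\mu_b$. Implicit differentiation gives
$$\sqrt K|\dot\mu_b|+K|\ddot\mu_b|+|\dot t_b|/\sqrt K+|\ddot t_b|\le C_L.$$
Put $\Psi_r(x)=(f-D_{b+rw})(x(r))$. By (3.6), $\hat f(b+rw)=\log\gamma_b[e^{\Psi_r}]$, so
$$\partial_w^2\hat f=\pi_b[\ddot\Psi]+\operatorname{Var}_{\pi_b}\dot\Psi.$$
Let $\rho=|x(r)|^2-t_{b+rw}$. Its $\gamma_b$-mean vanishes for every $r$. Hence $\rho$, $\sqrt K\dot\rho$ and $K\ddot\rho$ are centered standard polynomials. Moreover,
$$D_{b+rw}(x(r))=\rho^2\int_0^1(1-z)\Phi''(t_{b+rw}+z\rho)\,dz.$$
Every term in the first two $r$-derivatives of this expression contains at least two of these centered polynomials. Thus (R1) and (4.7) give $\pi_b|\ddot D|+\pi_b|\nabla\dot D|^2\le C_L\varepsilon^2$.

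The other part of $\dot\Psi$ is $u\cdot\dot x$. Its gradient $H\dot x-\dot\mu_bGu/2$ has $L^2$ norm $O_L(\varepsilon)$. Proposition 4.1 then gives
$$\operatorname{Var}_{\pi_b}\dot\Psi\le C_L\varepsilon^2,\tag{4.8}$$
and (b) follows.

(c) Let $g=\sqrt{\mu_b}(x'-m)$ and $Y(b)=\operatorname{Cov}_{\pi_b}(g)-I$. By (3.7) and Lemma 3.1, $\nabla^2\hat f$ differs from $Y/\mu_b$ by a matrix of rank at most one and norm at most $L$. In particular, $\|Y\|_F\le C_L\varepsilon\sqrt K$.

The variable $g$ is unchanged by the transport $x(r)$. Put $\bar g=g-\pi_b[g]$. For a symmetric matrix $J$, Proposition 4.1 and (4.8) give
$$|\operatorname{tr}(J\dot Y)|=|\operatorname{Cov}_{\pi_b}(\bar g\cdot J\bar g,\dot\Psi)|\le C_L\varepsilon\|J\|_F.$$
Thus $Y/\mu_b$ is $C_L\varepsilon$-Lipschitz in Frobenius norm, which proves (c). ∎

## 5 Projection on the top eigenspace and contraction of the error

Proposition 4.2 allows the error to grow by a constant factor. We now show that a sufficiently long step reduces it.

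In this section we consider the step $\theta_k<\theta_{k+1}$. We write $\kappa=\kappa_k$ and $\delta=\kappa_{k+1}/\kappa_k$, and set
$$\tau_k=\kappa_k^{1/2}+K_k^{-1/2}.$$
The number $\varepsilon\ge K^{-1/4}$ is assumed small in terms of $\delta$. By (3.5) and Lemma 3.3(b), a positive fraction of the entries $G_{ii}$ are at least $1/2$. Hence $\operatorname{tr}G\asymp K$ on $B'$, and in particular $t_0\asymp K$.

### 5.1 Typical fields

We need the following static estimate, which is proved in Appendix B.

**Proposition 5.1.** Let $\ell_1=\dots=\ell_K\ge\theta_k$, and let $\ell_i=\lambda_i$ for $i>K$. Let $h\in\mathbb R^K$ satisfy $|h|^2\lesssim K\kappa$. Suppose that
$$\frac{|h|^2}{(z-\ell_1)^2}+\sum_i\frac1{z-\ell_i}=N,\qquad z-\ell_1\asymp z-\theta_k\asymp\kappa.$$
Let $Z$ be the average of $\exp(\frac12\sum_i\ell_iy_i^2+h\cdot y)$ over $\sigma$, and put
$$X=\log Z-\frac12\Big\{\frac{|h|^2}{z-\ell_1}+N(z-1)-\sum_i\log(z-\ell_i)\Big\}.$$
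There is a number $c_*$, depending only on $N,K,\kappa$, such that $\mathbb Ee^{2(X-c_*)}\lesssim e^{CK\sqrt\kappa}$. If $h=0$, then also $|X-c_*|\lesssim1$ with probability $1-O(N^{-1/5})$.

**Lemma 5.2.** Outside an event of probability $K^{-1}+O(N^{-1/5})$, condition $\mathsf H^+_k(\varepsilon)$ implies that the medians of $|u|$ and $\|H\|_F$ on the sphere $\{|x|^2=t_0\}$ are $O(\tau_k^{1/8}\sqrt K)$.

*Proof.* Write $\tau=\tau_k$ and $\gamma=\mathcal N(0,(t_0/K)I)$. Take $p$ at $b=0$, and define $v$ by $pv/(p-v)=\kappa t_0/K$. Then $p-v\asymp\kappa$. Repeating the derivation of (3.6) with $\Gamma=vI$ shows that $\log\gamma[e^{f-D_0}]$ is the variable $X$ of Proposition 5.1 for $\ell_1=\theta_k+v$ and $h=0$. For $x\in B$, the value $f(x)$ is the variable $X$ for $\ell_1=\theta_k$ and $h=\sqrt\kappa\,x$.

Proposition 5.1 and Markov's inequality show that, outside an event of the stated probability,
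$$\gamma[e^{f-f(0)-D_0}]\gtrsim1,\qquad\gamma[e^{2(f-f(0))}\mathbf 1_B]\le e^{C\tau K}.$$
Let $\Lambda(r)=\log\gamma[e^{r\tilde f}]$, with $\tilde f$ as in (4.6). Then $\Lambda(1)\ge-C$ and $\Lambda(2)\lesssim\tau K$. By convexity, the measure $\tilde\gamma\propto e^{\tilde f}\gamma$ has relative entropy
$$\operatorname{KL}(\tilde\gamma|\gamma)=\Lambda'(1)-\Lambda(1)\le\Lambda(2)-2\Lambda(1)\lesssim\tau K.$$

Rescale so that $\gamma$ is standard. By (4.6), we may assume that $\|\nabla^2\tilde f\|\le1$ and $|\nabla\tilde f|\le\sqrt K$. For $0<r\le1/2$, the change of variables $x\mapsto x-r\nabla\tilde f(x)$ shows that $\gamma[e^\phi]=1$, where
$$\phi=\log\det(I-r\nabla^2\tilde f)+r\,x\cdot\nabla\tilde f-\frac{r^2}2|\nabla\tilde f|^2\ge r\big(x\cdot\nabla\tilde f-\operatorname{tr}\nabla^2\tilde f\big)-2r^2K.$$
The entropy inequality gives $\tilde\gamma[\phi]\lesssim\tau K$. By integration by parts, the last bracket has $\tilde\gamma$-mean $\tilde\gamma|\nabla\tilde f|^2$. Taking $r=\sqrt\tau$, we find $\tilde\gamma|\nabla\tilde f|^2\lesssim\sqrt\tau K$. The Gaussian transport inequality transfers this bound to $\gamma$.

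To bound the Hessian, let $\tilde x=\sqrt{1-r^2}\,x+rg$, where $x$ and $g$ are independent standard Gaussians. Integration by parts and Bessel's inequality give
$$\big\|\mathbb E[\nabla^2\tilde f(\tilde x)\mid x]\big\|_F^2\le r^{-2}\,\mathbb E\big[|\nabla\tilde f(\tilde x)|^2\mid x\big].$$
Except with probability $e^{-c_\delta K}$, both points lie where $\tilde f=f-f(0)$. Property (iii) therefore yields
$$\gamma\|\nabla^2\tilde f\|_F\lesssim(\tau^{1/4}/r+r)\sqrt K+K^{1/4}.$$
Take $r=\tau^{1/8}$. Under $\gamma$, the distance of $x$ from the sphere has mean $O(1)$, and the direction of $x$ is uniform. Properties (i) and (iii), together with Markov's inequality, give the bounds on the medians. ∎

### 5.2 Arbitrary fields

**Proposition 5.3.** Suppose that $\delta$ is smaller than an absolute constant and that $\tau_k^{1/8}\le\delta^{2/3}\varepsilon$. Outside an event of probability $2K^{-1}+O(N^{-1/5})$, condition $\mathsf H^+_k(\varepsilon)$ implies
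$$\|\nabla^2f_{k+1}\|\le C\delta^{1/12}\varepsilon\qquad\text{on }B_{k+1},$$
where $C$ does not depend on $\delta$.

*Proof.* We have $\nabla^2f_{k+1}=\delta(1-\delta)^{-2}\nabla^2\hat f$. It therefore suffices to show that $|\partial_w^2\hat f(b)|\lesssim\delta^{-11/12}\varepsilon$ for all $b\in B'$ and all unit vectors $w$.

*Step 1: sizes of the parameters.* We have $K'\asymp\delta^{3/2}K$. On $B'$ we also have $p'\asymp\delta\kappa$ and $|h'|^2\lesssim\delta\kappa K'$. Equations (3.5) and (3.10) give
$$\mu_b\asymp\delta,\qquad|m|^2\lesssim\delta^{1/2}K,\qquad\operatorname{tr}G^j\lesssim\delta^{3/2-j}K\quad(2\le j\le5).$$
Lemma 3.1 at $\theta_{k+1}$ and (3.4) at $\theta_k$ give
$$|t_b-t_0|\lesssim\delta K,\qquad K|\dot\mu_b|+|\dot t_b|\lesssim\delta^{-1/4}\sqrt K,\qquad K|\ddot\mu_b|+|\ddot t_b|\lesssim\delta^{-3/2}.$$
Substituting into (4.5), we find $\gamma_b|\dot x|^2\lesssim\delta^{-2}$ and $\gamma_b|\ddot x|^2\lesssim\delta^{-9/2}/K$.

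*Step 2: a corrector for the trace.* Random rotations do not reduce the scalar part of $H$, so we cancel it by adding a term of negligible mean. Since $\nabla V_b=G^{-1}(x-m)+(\mu(|x|^2)-\mu_b)x-u$, integration by parts and (4.7) give
$$\pi_b[\operatorname{tr}(GH)-u\cdot(x-m)]=\pi_b\big[(\mu(|x|^2)-\mu_b)\,x\cdot Gu-u\cdot Gu\big]=O_\delta(\varepsilon^2K).$$
Define
$$\zeta=\frac{\gamma_b|\dot x|^2}{\operatorname{tr}G},\qquad v=\ddot x+\zeta(x-m),\qquad\Theta_{b,w}(x)=\dot x\cdot H\dot x-\zeta\operatorname{tr}(GH)+u\cdot v.$$
As $\zeta\lesssim\delta^{-2}/K$, Proposition 4.2(b) becomes
$$\partial_w^2\hat f(b)=\pi_b[\Theta_{b,w}]+O_\delta(\varepsilon^2).\tag{5.1}$$

Differentiating $\gamma_b|x(r)|^2=t_{b+rw}$ gives $\gamma_b[x\cdot\dot x]=\dot t_b/2$ and $\gamma_b[x\cdot v]=\ddot t_b/2$. For a large absolute constant $C$, let $\mathcal T_{b,w}$ be the set where
$$\begin{gathered}\big||x|^2-t_0\big|\le C\delta K,\qquad\big||\dot x|^2-\zeta\operatorname{tr}G\big|\le1,\qquad|x\cdot\dot x|\le C\delta^{-1/4}\sqrt K,\\ |v|^2\le C\delta^{-9/2}/K,\qquad|x\cdot v|\le C\delta^{-3/2}.\end{gathered}$$
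After multiplication by a power of $K$, each condition concerns a standard polynomial, and can fail only if that polynomial deviates from its mean by $c_\delta K$. Hence $\gamma_b(\mathcal T_{b,w}^c)\le Ce^{-c_\delta K}$.

Let $\mathcal T^+_{b,w}$ be the same set with the five bounds doubled. It is contained in $B$. Neither set depends on $O$.

*Step 3: a fixed point $x$.* Replace $O$ by $(R^{\mathsf T}\oplus I)O$, where $R$ is an independent Haar element of $O(K)$. This preserves the law of $O$ and replaces $f$ by $f\circ R$. Condition $\mathsf H_k^+(\varepsilon)$ and the medians in Lemma 5.2 are unaffected. We may therefore fix a function satisfying that condition and those median bounds, and use only the randomness of $R$.

Put $\Upsilon=\delta^{4/3}K$. We claim that, for fixed $b$, $w$ and $x\in\mathcal T^+_{b,w}$,
$$\mathbb P_R\big[|\Theta_{b,w}(x)|>C\delta^{-11/12}\varepsilon\big]\le Ce^{-\Upsilon}.\tag{5.2}$$
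Each bound in the rest of this step fails with probability $O(e^{-\Upsilon})$.

The point $Rx$ is uniform on a sphere of radius $\sqrt{t_0}+O(\delta\sqrt K)$. Concentration on the sphere, Lemma 5.2, and properties (i) and (iii) give
$$|u(x)|+\|H(x)\|_F\lesssim\varepsilon\sqrt\Upsilon.$$
Condition on $Rx$. What remains is a Haar rotation of the hyperplane $x^\perp$. Write $\hat x=x/|x|$, and use the superscript $\perp$ for projections and compressions to this hyperplane. Concentration of linear forms gives
$$|u\cdot v^\perp|\lesssim\delta^{2/3}|u||v|,\qquad|\hat x\cdot H\dot x^\perp|\lesssim\delta^{2/3}\varepsilon|\dot x|.$$

Let $\bar H=\operatorname{tr}H^\perp/(K-1)$. For every fixed positive semidefinite matrix $J$ on $x^\perp$, we also have
$$|\operatorname{tr}(JH)-\bar H\operatorname{tr}J|\lesssim\delta^{4/3}\varepsilon\operatorname{tr}J.\tag{5.3}$$
To see this, take a unit vector $e\in x^\perp$. Jensen's inequality compares a uniform direction with a Gaussian vector, and gives
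$$\mathbb E\exp\big(\pm cK(e\cdot He-\bar H)/\varepsilon\big)\le\exp(C\|H\|_F^2/\varepsilon^2)\le e^{C\Upsilon}.$$
The bound persists under convex combinations of the matrices $ee^{\mathsf T}$. Markov's inequality then gives (5.3).

Apply (5.3) to $J=\dot x^\perp(\dot x^\perp)^{\mathsf T}$ and to $J=\zeta G^\perp$. Both traces are $O(\delta^{-2})$, and they differ by $O(\delta^{-1/2})$, since $|\hat x\cdot\dot x|\lesssim\delta^{-1/4}$. Replacing $\zeta G$ by $\zeta G^\perp$ costs $O_\delta(\varepsilon/K)$. Adding the mixed and radial entries of $H$, we get
$$|\dot x\cdot H\dot x-\zeta\operatorname{tr}(GH)|\lesssim\varepsilon\big(\delta^{-2/3}+\delta^{-7/12}+\delta^{-1/2}\big).$$
The tangential and radial parts of $v$ give
$$|u\cdot v|\lesssim\varepsilon\big(\delta^{4/3-9/4}+\delta^{2/3-3/2}\big).$$
The largest of these five terms is $\delta^{-11/12}\varepsilon$, which proves (5.2).

*Step 4: uniformity in $b$ and $w$.* Fix $x\in B$. Consider the quantities $\Theta_{b,w}(x)/\varepsilon$ and $K^{-1}\log(d\gamma_b/dx)$, and the five expressions defining $\mathcal T_{b,w}$ divided by their bounds. By (4.5) and Lemma 3.1, all of them are $\delta^{-C}$-Lipschitz in $(b/\sqrt K,w)$.

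Choose a net of pairs $(b,w)$ whose mesh, in these variables, is a sufficiently large power of $\delta$. For small $\delta$, its cardinality is at most
$$\exp\big(C\delta^{3/2}K\log(1/\delta)\big)\le e^{\Upsilon/4}.$$
By (5.2), Fubini's theorem and Markov's inequality, with probability at least $1-Ce^{-\Upsilon/4}\ge1-K^{-1}$ every point of the net satisfies
$$\gamma_b\big(x\in\mathcal T^+_{b,w}:|\Theta_{b,w}|>C\delta^{-11/12}\varepsilon\big)\le e^{-\Upsilon/2}.$$
The Lipschitz bounds extend this to all $(b,w)$, with $\mathcal T_{b,w}$, $2C$ and $e^{-\Upsilon/4}$ in place of $\mathcal T^+_{b,w}$, $C$ and $e^{-\Upsilon/2}$.

As $\varepsilon$ is small in terms of $\delta$, Proposition 4.2(a) gives $\pi_b(|\Theta_{b,w}|>2C\delta^{-11/12}\varepsilon)\le Ce^{-c_\delta K}$. The second moment of $\Theta_{b,w}$ is $O_\delta(\varepsilon^2)$, so this set contributes negligibly to (5.1). This completes the proof. ∎

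## 6 Proofs of the main results

### 6.1 The initial step

**Lemma 6.1.** With probability tending to one, $\mathsf H_0(Ca\log(1/a))$ holds.

*Proof.* Let $g_1,\dots,g_N$ be independent standard Gaussian vectors in $\mathbb R^M$, and let $\Sigma=N^{-1}\sum_ig_ig_i^{\mathsf T}$. The function $F_0$ has the same law as
$$h\mapsto\sum_i\log\cosh(g_i\cdot v),\qquad v=\Sigma^{-1/2}h/\sqrt N.$$
With probability tending to one, $\|\Sigma-I\|\lesssim a$. We claim that, also with probability tending to one,
$$\frac1N\sum_i\tanh^2(g_i\cdot v)(g_i\cdot w)^2=|v|^2+2(v\cdot w)^2+O(a^2\log(1/a))\tag{6.1}$$
uniformly over $|v|^2\lesssim a$ and $|w|=1$.

Each summand lies between $Y_1$ and $Y_1+Y_2$, where
$$Y_1=\tanh^2(g\cdot v)\min\{(g\cdot w)^2,1/a\},\qquad Y_2=((g\cdot w)^2-1/a)_+.$$
We have $\mathbb EY_1=|v|^2+2(v\cdot w)^2+O(a^2)$ and $\mathbb EY_2=O(a^2)$. Moreover, $\mathbb E[Y_j^2e^{Y_j/8}]\lesssim a^2$. So each empirical mean deviates by more than $t$ with probability at most $2e^{CM-Nt/8}$. When $\|\Sigma\|\le2$, these means are $O(1/a)$-Lipschitz in $(v,w)$. A union bound over a net of mesh $a^3$ proves (6.1).

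At $\theta=0$, equation (3.3) reads $|h|^2=Np(p-1)$. For $|h|^2\lesssim aN$, this gives
$$\nabla^2F^{\rm sp}_0=(1-|h|^2/N)I-2hh^{\mathsf T}/N+O(a^2).$$
By (6.1), $\nabla^2F_0$ has the same expansion, with error $O(a^2\log(1/a))$.

Consider the step $0<\theta_0$. Here $K=K'=M$ and $1-7a\le\theta_0\le1-3a$. Take
$$s=1/a,\qquad B=\{x:p_0(\sqrt s\,x)\le1+10Pa\},\qquad B'=\{b:p'\le P\kappa_0\}.$$
The explicit formula for $p_0$ gives (R1), and shows that $\mu_b\asymp1$ and $\mu(t_B)-\mu_b\ge1$ on $B'$. The expansions above give (R3) with $\varepsilon\lesssim a\log(1/a)$. Since $\tanh^2$ increases along rays, so does $\nabla^2W$. Hence $\nabla^2W\succeq(\mu(t_B)-\varepsilon)I$ outside $B$, which completes (R2).

The step is thus regular with an absolute $L$. Since $s\kappa_0=5$, Proposition 4.2(b) gives (i), and (4.4) gives (ii). ∎

### 6.2 Induction over the scales

Let $U_k$ be the least constant such that
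$$\operatorname{Var}_{\theta_k,h}\varphi\le\frac{U_k}{\bar p_k(h)}\,\mathcal E_{\theta_k,h}(\varphi)\qquad\text{for all }h\text{ and }\varphi.$$

**Lemma 6.2.** Assume $\mathsf H_k(\varepsilon)$, where $\varepsilon\ge K_k^{-1/4}$ is small in terms of $\delta=\kappa_{k+1}/\kappa_k$. Then (ii) holds at level $k+1$, and $U_{k+1}\le(1+C_\delta\varepsilon)U_k$.

*Proof.* In (4.4) we have $p'_*=\bar p_{k+1}(h')$, which gives (ii).

For the second claim, use (3.8) with the weight from Proposition 4.1. It suffices to prove the pointwise bound
$$\frac{1+\kappa_k\omega\|\nabla^2F_{\theta_k}(h)\|}{\bar p_k(h)}\le\frac{1+C_\delta\varepsilon}{p'_*}.\tag{6.2}$$
On $\mathcal B$, the left-hand side is at most $(1+C\varepsilon)/p_{\theta_k}(0)$. By (3.9), this is at most $1/(P\kappa_{k+1})\le1/p'_*$.

Outside $\mathcal B$, put $p_*=\Delta+p'_*\le2\kappa_k$. By Lemma 3.1 and $\mathsf H_k(\varepsilon)$, both $1/\bar p_k(h)$ and $\|\nabla^2F_{\theta_k}(h)\|$ are at most $(1+C_\delta\varepsilon)/p_*$. Also, $\kappa_k/\mu_{b_*}=\Delta p_*/p'_*$. Up to a factor $1+C_\delta\varepsilon$, the left-hand side of (6.2) is therefore at most
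$$\frac{1+\Delta/p'_*}{p_*}=\frac1{p'_*}.\qquad∎$$

We can now fix the remaining constants. For even $k$, Proposition 4.2 and Lemma 6.2 show that $\mathsf H_k(\varepsilon)$ implies $\mathsf H^+_{k+1}(C_1\varepsilon)$. Here $C_1\ge1$ is absolute, because $\delta_1$ is.

Choose $\delta_2$ so small that Proposition 5.3 applies and its factor satisfies $CC_1\delta_2^{1/12}\le1/2$. Then choose $C_2\ge1$ such that $\tau_{k+1}^{1/8}\le\delta_2^{2/3}C_2\tau_k^{1/8}$ for even $k$. From now on $\delta_2$ and $C_2$ are absolute constants. With $C$ as in Lemma 6.1, define, for even $k$,
$$\varepsilon_0=\max\{Ca\log(1/a),C_2\tau_0^{1/8}\},\qquad\varepsilon_{k+1}=C_1\varepsilon_k,\qquad\varepsilon_{k+2}=\max\{\varepsilon_k/2,C_2\tau_{k+2}^{1/8}\}.$$
Both $\kappa_k$ and $K_k$ decrease geometrically, so
$$\sum_{k\le n}\varepsilon_k\lesssim a^{1/16}+K_n^{-1/16},\qquad K_n\gtrsim Q^3.$$
All smallness requirements are thus met if $\alpha_0$ is small and $Q$ is large. Lemma 6.1, Lemma 6.2 and Proposition 5.3 show that $\mathsf H_k(\varepsilon_k)$ holds for every $k\le n$, outside an event of probability $O(K_n^{-1})+o(1)$. This is less than $\eta/2$ for large $Q$ and $N$.

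We recall the spectral condition [EKZ, Theorem 1]. An Ising measure with interaction $\frac12\sigma\cdot J\sigma$, where $0\preceq J\prec I$, satisfies $t_{\rm rel}\le(1-\|J\|)^{-1}$ in any external field. This gives $U_0\le P\kappa_0/(1-\theta_0)\lesssim1$. Since the errors are summable, Lemma 6.2 yields
$$U_n\lesssim1.\tag{6.3}$$

### 6.3 Proof of Theorem 2.1

If $\beta\le\beta_c-2a$, then $\lambda_1\le1-a/2$ with probability tending to one. The spectral condition gives $t_{\rm rel}\le2/a$, and the test function $\sigma_1$ gives $t_{\rm rel}\ge1$. This proves the theorem in that range.

For the remaining values of $\beta$, we work on the event constructed above. Since $\kappa_n\asymp\kappa_*$, it suffices to show that $t_{\rm rel}$ has order $1/\kappa_n$. Consider the last step $\theta_n<\lambda_1$, with $s=\kappa_n$ and $b=0$. By Lemma 3.3(a), $\kappa_n/2\le\Delta\le2\kappa_n$.

*Upper bound.* By (3.8), (6.3) and (ii), it is enough to bound the Poincaré constant of $\pi_0$.

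Suppose first that $\beta_c-\beta\ge QN^{-1/3}$. Lemma 3.3(c) gives $\kappa_n\lesssim p'\le p_{\theta_n}(0)$. By (3.9) and Lemma 3.4, the step is regular with $B'=\{0\}$. Proposition 4.1 bounds the Poincaré constant by an absolute constant.

Otherwise $|\beta_c-\beta|\le QN^{-1/3}$, and so $K_n\lesssim Q^3/a$. By (ii), we have $\nabla^2V_0\succeq\frac14I$ outside $B_n$, and $\nabla^2V_0\succeq-CI$ inside. Add to $V_0$ a radial function whose radial derivative is $(C+1)|x|$ on $B_n$, then decreases to zero with slope $-1/8$, and stays zero afterwards. The sum is $\frac18$-strongly convex, and the added function has oscillation $O(K_n)$. The Bakry–Émery and Holley–Stroock criteria bound the Poincaré constant by $Ce^{CK_n}$, which is bounded in terms of $\alpha$ and $Q$.

*Lower bound.* Interpolate linearly between the interactions of $\nu_{\theta_n,0}$ and $\nu$. The log-partition function is convex along this interpolation. Comparing its derivatives at the two endpoints gives
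$$\sum_{i\le K_n}\Gamma_{ii}\,\nu[y_i^2]\ge\operatorname{tr}\big(\Gamma\nabla^2F_{\theta_n}(0)\big)\ge\Big(\frac1{p_{\theta_n}(0)}-\frac{\varepsilon_n}{\kappa_n}\Big)\operatorname{tr}\Gamma.$$
Hence $\nu[y_i^2]\gtrsim1/\kappa_n$ for some $i$. By symmetry $\nu[y_i]=0$, and $\mathcal E(y_i)\le\sum_jO_{ij}^2=1$. Thus $t_{\rm rel}\gtrsim1/\kappa_n$. ∎

### 6.4 Proof of Theorem 2.2

For fixed $\beta$ we have $\beta_c-\beta\ge QN^{-1/3}$ for every $Q$ and all large $N$. The constants above then do not depend on $Q$, so the estimates hold with probability tending to one. This gives the bound on $t_{\rm rel}$.

We next claim that $\|\nabla^2F_\theta(h)\|\le D_0(\alpha,\beta)$ for all $\theta$ and $h$. For $\theta\le1-a/2$, use the step from $0$. Since $\nabla^2F_0\preceq I$, strong convexity and (3.7) give the bound $(1-\theta)^{-1}$.

Any other $\theta$ lies in an interval $(\theta_k,\theta_{k+1}]$, where we set $\theta_{n+1}=\lambda_1$. Use the step from $\theta_k$. If $\Delta\le p_{\theta_k}(0)/4$, then (ii), strong convexity and (3.7) give the bound $4/p_{\theta_k}(0)$. If not, Lemma 3.4 applies with $B'=\{0\}$, and (4.4) gives the bound $C/\kappa_k$. The claim follows, because $\kappa_k\ge\kappa_*$.

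Now divide $[0,\lambda_1]$ into a bounded number of steps with $\Delta\le1/(2D_0)$. In each step, the mixing law of $h$ is $1/(2\Delta)$-strongly log-concave. For $\varphi>0$, let $\psi(h)=\nu_{\theta,h}[\varphi]$. The claim and the entropy inequality give $|\nabla\psi|^2\le2D_0\,\psi\operatorname{Ent}_{\theta,h}\varphi$. The Bakry–Émery logarithmic Sobolev inequality then yields
$$\operatorname{Ent}_{\theta',h'}\varphi=\mathbb E\operatorname{Ent}_{\theta,h}\varphi+\operatorname{Ent}\psi\le2\,\mathbb E\operatorname{Ent}_{\theta,h}\varphi,$$
where $\mathbb E$ and $\operatorname{Ent}\psi$ refer to the mixing law.

At $\theta=0$ the measure is a product, so entropy tensorizes. Averaged conditional entropies are concave in the measure. It follows that
$$\operatorname{Ent}_\nu\varphi\le D_1\sum_i\nu\big[\operatorname{Ent}(\varphi\mid\sigma_j,\ j\neq i)\big],\qquad D_1=D_1(\alpha,\beta).$$
Relative entropy therefore decays at rate at least $1/D_1$ along the dynamics. From any starting point it is initially $O(N)$, and Pinsker's inequality gives $t_{\rm mix}\le D\log N$. ∎

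## Appendix A. The Wishart spectrum

Let $\mathcal N(x)=\#\{i:\lambda_i>x\}$. Let $\varrho$ be the Marchenko–Pastur law with an atom of mass $1-a^2$ at zero and density
$$\frac{\sqrt{(\lambda_+-x)(x-\lambda_-)}}{2\pi\beta x}\quad\text{on }[\lambda_-,\lambda_+],\qquad\lambda_-=\beta(1-a)^2.$$
We use three known facts; see [Da] for an account of them.

- For the complex Wishart matrix of the same size, the counting function is distributed as a sum of independent Bernoulli variables. Its mean is $N\varrho(x,\infty)+O_\alpha(1)$, uniformly in $x$ [GT].
- Superimpose the spectra of independent real Wishart matrices of sizes $M\times N$ and $(M+1)\times(N+1)$, with the same normalization. The even-indexed points have the law of the complex $M\times N$ spectrum [FR].
- The variables $N^{2/3}(\lambda_1-\lambda_+)$ are tight [Jo], and $\lambda_M-\lambda_-\to0$ in probability.

By interlacing, the means of the two real counting functions differ by $O(1)$. Since they are independent, the first two facts give
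$$\mathbb E|\mathcal N(x)-N\varrho(x,\infty)|\le C_\alpha\big(1+\sqrt{N\varrho(x,\infty)}\big).\tag{A.1}$$

*Proof of Lemma 3.3.* Part (a) follows from the third fact. For $\kappa\le5a$ we have $\varrho(\lambda_+-\kappa,\infty)\asymp\sqrt a\,\kappa^{3/2}$. By (A.1), the estimate on $K_{\lambda_+-\kappa}$ fails with probability $O_\alpha((N\kappa^{3/2})^{-1/2})$.

Let $g(z)=\int\varrho(dx)/(z-x)$ and $g_\theta(p)=\int\varrho(dx)/(p+(\theta-x)_+)$. The Marchenko–Pastur equation $z=1/g+a^2\beta/(1-\beta g)$ gives $g(\lambda_+)=\beta_c/\beta$. Hence $|g(\lambda_+)-1|\lesssim\sqrt{a\kappa_*}$. From the density,
$$g(\lambda_+)-g(\lambda_++w)\gtrsim\sqrt{aw}\qquad(0<w\le1),$$
with a matching upper bound for $w\le5a$.

Let $\theta=\lambda_+-\kappa$. Comparing integrands gives
$$g_\theta(p)\le g(\theta+p)\quad(p\ge\kappa),\qquad g_\theta(p)\ge g(\lambda_+)+\sqrt{a\kappa}\,(c\kappa/p-C)\quad(p\le\kappa).$$
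For suitable absolute constants, we therefore have $g_\theta(C\kappa)\le1-\sqrt{a\kappa}$ and $g_\theta(c\kappa)\ge1+\sqrt{a\kappa}$.

Since $S_\theta(p)=\int_0^\infty\mathcal N(\theta-w)(p+w)^{-2}dw$, estimate (A.1) gives
$$\mathbb E|S_\theta(p)-Ng_\theta(p)|\le C_\alpha\sqrt N\kappa^{-1/4}\qquad(p\asymp\kappa,\ 0\le\lambda_+-\theta\le\kappa).\tag{A.2}$$
Thus $c\kappa\le p_\theta(0)\le C\kappa$, except with probability $O_\alpha((N\kappa^{3/2})^{-1/2})$. These probabilities sum to $O_\alpha(Q^{-3/2})$ over the dyadic scales, which proves (b).

In case (c), we have $g(\lambda_+)\ge1+\sqrt{a\kappa_*}$. For $w=c\kappa_*$ with $c$ small, it follows that $g(\lambda_++w)\ge1+\frac12\sqrt{a\kappa_*}$. By (A.2) and tightness, both $S_{\lambda_+}(w)>N$ and $\lambda_1\le\lambda_++w/2$ hold with probability close to one. Then $\sum_i(\lambda_++w-\lambda_i)^{-1}>N$, so $p_{\lambda_1}(0)\ge w/2$. ∎

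## Appendix B. Comparison of the cube and the sphere

We prove Proposition 5.1 by the second moment method of [Co, DH], conditionally on the spectrum. Put
$$U(y)=\tfrac12\sum_i\ell_iy_i^2+h\cdot y,\qquad d_i=z-\ell_i,\qquad q_h=\frac{|h|^2}{Nd_1^2}.$$
Let $Z^{\rm sp}=\mathbb EZ$. This is the average of $e^U$ over the sphere $|y|^2=N$. We write $\langle\cdot\rangle$ for the expectation over two independent samples $y,y'$ of the spherical Gibbs measure, and set $R=y\cdot y'/N$.

*First moment.* Let $Y$ be Gaussian with mean $h/d_1$ and covariance $\operatorname{diag}(1/d_i)$, so that $\mathbb E|Y|^2=N$. Conditioned on $|Y|^2=N$, it has the spherical Gibbs law. Completing the square shows that $\mathbb Ee^X$ is the density of $|Y|^2$ at $N$, multiplied by a constant that depends only on $N$.

By (3.10), $\operatorname{Var}|Y|^2\lesssim K/\kappa^2$. Moreover, $|Y|^2$ is the sum of $\chi^2_{K-1}/d_1$ and an independent variable. The density of the first summand is $O(\kappa/\sqrt K)$ everywhere, and has this order within $O(\sqrt K/\kappa)$ of its mean. By Chebyshev's inequality for the second summand, the density of $|Y|^2$ at $N$ has order $\kappa/\sqrt K$. Hence $\mathbb Ee^X\asymp e^{c_*}$ for a number $c_*$ as in the statement.

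Since $Nq_h^4\lesssim K\sqrt\kappa$, it remains to prove that
$$\mathbb E(Z/Z^{\rm sp})^2\lesssim e^{CNq_h^4},\qquad\text{and}\qquad\mathbb E(Z/Z^{\rm sp})^2\le1+CN^{-1/5}\ \text{ if }h=0.\tag{B.1}$$

*The spherical overlap.* Let $0<\zeta\le1$. On the sphere, $\pm NR=N-|y\mp y'|^2/2$. Thickening the sphere to the shell $N\le|y|^2\le N+1$ changes the Gaussian densities and the factor $e^{-\zeta|y\mp y'|^2/2}$ by bounded factors. If $Y'$ is an independent copy of $Y$, the density estimate above gives
$$\langle e^{\pm\zeta NR}\rangle\le N^Ce^{\zeta N}\,\mathbb Ee^{-\zeta|Y\mp Y'|^2/2}\le N^C\exp\Big(\zeta Nq_h+\sum_i\Big[\frac\zeta{d_i}-\frac12\log\Big(1+\frac{2\zeta}{d_i}\Big)\Big]\Big).$$
By Lemma 3.3(b), $\#\{i:d_i\le t\}\lesssim Nt^{3/2}$ for all $t>0$. Each bracket is at most $\min\{\zeta/d_i,\zeta^2/d_i^2\}$, so the sum is $O(N\zeta^{3/2})$. Taking $\zeta=cr^2$ gives
$$\langle\mathbf 1_{|R|\ge q_h+r}\rangle\le N^Ce^{-cNr^3}\qquad(0<r\le1).\tag{B.2}$$

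*Small overlaps.* Let $\mathcal J(q)$ be the average of $e^{U(y)+U(y')}/(Z^{\rm sp})^2$ over pairs on the sphere with overlap $q$. Let $\mathsf b(q)$ be the probability that two uniform points of the cube have overlap $q$. Let $\mathsf s(q)\propto(1-q^2)^{(N-3)/2}$ be the corresponding density on the sphere. Then
$$\mathbb E(Z/Z^{\rm sp})^2=\sum_q\mathsf b(q)\mathcal J(q),$$
and $\mathsf s\mathcal J$ is the density of $R$ under $\langle\cdot\rangle$.

Fix a small absolute constant $q_0$. For $|q|\le q_0$ and $|q'-q|\le1/N$, Stirling's formula gives
$$\mathsf b(q)\le\frac2N\,\mathsf s(q')\,e^{C(Nq'^4+|q'|+1/N)}.$$
Changing $q$ moves $y'$ with velocity $(y-qy')/(1-q^2)$. This expresses $\mathcal J'(q)$ as an average of $\nabla U(y')\cdot(y-qy')/(1-q^2)$ with the same weight as in $\mathcal J(q)$. On the cell $|q'-q|\le1/N$, bound $\mathcal J(q)$ by the mean of $\mathcal J$ plus the integral of $|\mathcal J'|$. Summing over cells gives
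$$\sum_{|q|\le q_0}\mathsf b(q)\mathcal J(q)\le\Big\langle e^{C(NR^4+|R|+1/N)}\Big(1+\frac CN|\nabla U(y')\cdot(y-Ry')|\Big)\mathbf 1_{|R|\le2q_0}\Big\rangle.$$
The middle factor is bounded. If $q_0$ is small enough, (B.2) shows that the region $|R|\ge q_h+N^{-0.31}$ contributes $O(N^{-1}e^{CNq_h^4})$. The whole sum is therefore $O(e^{CNq_h^4})$.

If $h=0$, the exponential is $1+O(N^{-1/5})$ on the remaining region. In addition,
$$\Big\langle\Big(\sum_i\ell_iy_iy_i'\Big)^2\Big\rangle=\sum_{i,j}\ell_i\ell_j\langle y_iy_j\rangle^2\le\ell_1^2N^2\langle R^2\rangle.$$
The middle factor thus has mean $1+O(\langle R^2\rangle^{1/2})=1+O(N^{-0.31})$, and the sum is at most $1+CN^{-1/5}$.

*Large overlaps.* Let $\Pi$ be the projection on $\mathbb R^M$. On the sphere, $U(y)\le\frac12|\Pi y|^2+CaN$. Jensen's inequality gives $Z^{\rm sp}\ge1$.

The vectors $(y\pm y')/\sqrt2$ are orthogonal, with squared lengths $N(1\pm q)$. Let $e_\pm$ be their directions. The variable $|\Pi e_+|^2$ has law $\mathrm{Beta}(M/2,(N-M)/2)$. Given $e_+$, the variable $|\Pi e_-|^2$ is stochastically dominated by $\mathrm{Beta}(M/2,(N-1-M)/2)$. Both densities are at most $\exp(CaN-Nx/2-Nx^2/4)$ on $[0,1]$. Consequently,
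$$\mathcal J(q)\le e^{CaN}\prod_\pm\sup_{x\ge0}e^{N(\pm qx/2-x^2/4)}=e^{CaN+Nq^2/4}.$$
Since $\mathsf b(q)\le e^{-Nq^2/2}$, the overlaps with $|q|>q_0$ contribute $O(e^{-cN})$ once $a$ is small in terms of $q_0$. This proves (B.1), and Chebyshev's inequality completes the proof of Proposition 5.1. ∎
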